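# Archimedean Heights and the Admissibility of Variations of Mixed Hodge Structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a converse to the $\mathrm{SL}_2$-orbit theorem for variations of mixed Hodge structure with arbitrary weight filtration. A variation is admissible if and only if its period map has finite area in the twisted Hodge metric. Equivalently, its Betti area is finite and its archimedean heights grow at most logarithmically. We also determine how a non-admissible variation degenerates: either exponentially, or like a power of $\log|s|$ whose exponent depends only on the weight filtration and the local monodromy.

## §1. Introduction

A variation of pure polarized Hodge structure over the punctured disk $\Delta^*$ cannot degenerate badly. Its period map obeys a Schwarz lemma, and from this metric fact Schmid [S] derived the limiting mixed Hodge structure.

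Variations of mixed Hodge structure have no such automatic regularity. Deligne [D1, 1.8.15] asked for a class of good variations, and Steenbrink and Zucker [SZ] defined one by assuming that two objects exist: the limiting Hodge filtration and the relative weight filtration. Such variations are called *admissible*.

Admissibility is known to imply strong metric estimates. For two classes of weight filtrations, Pearlstein [P] proved an $\mathrm{SL}_2$-orbit theorem and deduced that the archimedean height of a family of cycles equals $-\mu\log|s|+O(1)$. Kato, Nakayama and Usui [KNU] treated all weight filtrations in any number of variables; see also [HP].

In this article we reverse the implication. Write $s=e^{2\pi iz}$ and $z=x+iy$. Let $\theta$ be the derivative of the period map, and let $\delta$ be Deligne's operator, which measures the failure of a mixed Hodge structure to split over $\mathbb R$. Let $\theta_k$ and $\delta_k$ be their components which lower the weight by $k$. Then $\|\theta_1\|^2dx\,dy$ is the Betti form. The numbers $\|\delta_k\|^{2/k}$ are, up to normalization, the archimedean heights of Hain [H1] for $k=2$ and of Kato [Kat] in general. We show [Theorem (4.2)] that the following are equivalent:

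- (a) the variation is admissible;
- (b) the twisted metric $\sum_k y^{-k}\|\theta_k\|^2|dz|^2$ is bounded by a multiple of the Poincaré metric near $s=0$;
- (c) the twisted metric has finite area near $s=0$;
- (d) the Betti area is finite near $s=0$, and every height $\|\delta_k\|^{2/k}$ is $O(-\log|s|)$.

Thus the two conditions of Steenbrink and Zucker together say exactly that the Schwarz lemma holds. In §4 we deduce a criterion for admissibility over a base of any dimension. In §5 we show that a symmetric biextension is admissible as soon as its height is $o(\log^2|s|)$.

The necessity of (b)–(d) is not new, and the twisted metric comes from [KNU] and [HP]. For normal functions, the link between square integrability and local monodromy goes back to Zucker [Z]. The new assertions are the sufficiency of these conditions and the description of the non-admissible singularities.

The proof is given in §6–8. We attach to the weight filtration and monodromy a rational slope $\sigma\ge1$, equal to $1$ exactly when the relative weight filtration exists. Adapting the rescaling method of [CKS] and [KNU], we show that a period map with a limiting Hodge filtration converges, after rescaling, to a homogeneous orbit of slope $\sigma$. The main point is that the metric detects this orbit when $\sigma>1$. When there is no limiting Hodge filtration, a Laurent coefficient forces exponential growth.

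To illustrate, consider the section $\nu(z)=z$ of a constant elliptic curve $\mathbb C/(\mathbb Z+\mathbb Z\tau)$, and the section $\nu(z)=z^2$ of the family $\mathbb C/(\mathbb Z+\mathbb Zz)$. Both descend to normal functions on $\Delta^*$ with limiting Hodge filtrations. Their slopes are $2$ and $3$, and both have infinitely many zeros accumulating at the puncture. For the first, the twisted area of $\{1\le y\le R\}$ grows only like $\log R$. We shall see that this is the slowest possible divergence.

These results are analytic, and they fall short of the main open problems of the subject. They do not produce singularities of normal functions, and they say nothing about fields of definition of zero loci or positivity of heights over number fields.

## §2. Preliminary Remarks

Fix a real vector space $V$, an increasing filtration $W$, polarizing forms $Q_j$ on $Gr^W_j$, and Hodge numbers. Let $\mathcal D$ be the product of the classifying spaces of the graded pieces, with compact dual $\check{\mathcal D}$. Let $\check{\mathcal M}$ be the manifold of filtrations of $V_{\mathbb C}$ which induce a point of $\check{\mathcal D}$, and let $\mathcal M\subset\check{\mathcal M}$ be the preimage of $\mathcal D$. The group $G_{\mathbb C}$ of automorphisms preserving $W$ and the $Q_j$ acts transitively on $\check{\mathcal M}$, so $T_F\check{\mathcal M}=\mathfrak g_{\mathbb C}/F^0\mathfrak g_{\mathbb C}$.

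Put
$$\mathfrak u_k=\{\alpha\in gl(V_{\mathbb C})\mid \alpha W_j\subseteq W_{j-k}\text{ for all }j\},\qquad E_k=\bigoplus_j\operatorname{Hom}(Gr^W_j,Gr^W_{j-k})_{\mathbb C},$$
and $U_k=\exp\mathfrak u_k$ for $k\ge1$. The *class* of $g\in U_k$ is the image of $\log g$ in $\mathfrak u_k/\mathfrak u_{k+1}=E_k$. Taking classes is a homomorphism, invariant under conjugation by $U_1$.

The group $U_1$ acts simply transitively on the gradings $Y$ of $W$, and transitively on each fiber of $\check{\mathcal M}\to\check{\mathcal D}$. A grading identifies $V_{\mathbb C}$ with $Gr^W$, and so decomposes each $\alpha\in\mathfrak u_0$ into components $\alpha_k\in E_k$.

**Theorem 2.1 (Deligne; see [CKS, §2]).** *Each $F\in\mathcal M$ determines a functorial bigrading $V_{\mathbb C}=\bigoplus I^{p,q}$ of $F$ and $W$, depending real-analytically on $F$, such that $I^{p,q}$ projects isomorphically onto the $(p,q)$-part of $Gr^W_{p+q}$. Let $Y_F$ be the associated grading of $W$, and put $\Lambda_F=\bigoplus_{p,q<0}gl(V_{\mathbb C})^{p,q}$. There is a unique real element $\delta=\delta(F)\in\Lambda_F$ such that*
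$$\bar Y_F=e^{-2i\delta}.Y_F. \tag{2.2}$$

Each $F\in\mathcal M$ gives $E_k$ a polarized Hodge structure of weight $-k$, depending only on the image of $F$ in $\mathcal D$. We write $\|\cdot\|$ for its Hodge norm. For $k\ge1$,
$$E_k=F^0E_k\oplus\Lambda E_k\oplus\overline{F^0E_k},\qquad \Lambda E_k=\bigoplus_{p,q<0}E_k^{p,q}. \tag{2.3}$$

The derivative of a holomorphic map $F(z)$ into $\mathcal M$ has a unique representative $\theta\in\bigoplus_{p<0}\mathfrak g_{\mathbb C}^{p,q}$. Let $\theta_k$ and $\delta_k$ be the components of $\theta$ and $\delta$ relative to $Y_F$. The map is horizontal exactly when $\theta_k\in E_k^{-1,1-k}$ for all $k$.

**Lemma 2.4.** *Let $a$ be a real automorphism of $(V,W)$ which multiplies $Q_j$ by $\tau^j$ for each $j$, where $\tau>0$. Replacing $F(z)$ by $a.F(z)$ multiplies $\|\theta_k\|$ and $\|\delta_k\|$ by $\tau^{-k/2}$.*

*Proof.* By functoriality, $a$ transports the bigrading, $\theta$ and $\delta$. It acts on $E_k$ as $\tau^{-k/2}$ times an isometry between the two Hodge norms. ∎

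## §3. Limits and Slopes

Let $\mathcal V\to\Delta^*$ be a variation of graded-polarized real mixed Hodge structure with unipotent monodromy. Its period map $F(z)$ is a holomorphic horizontal map from the upper half-plane to $\mathcal M$, with $F(z+1)=e^N.F(z)$. Hence $\psi(s)=e^{-zN}.F(z)$ is a well defined map $\Delta^*\to\check{\mathcal M}$. Let $N_0$ be the endomorphism of $Gr^W$ induced by $N$. It acts on each $E_k$ by the adjoint action.

**Definition 3.1 [SZ], [Kas].** The variation $\mathcal V$ is *regular* if $\psi$ extends holomorphically to a map $\Delta\to\check{\mathcal M}$. It is *admissible* if it is regular and has a relative weight filtration. This is a filtration $M$ with $NM_j\subseteq M_{j-2}$ which induces on each $Gr^W_j$ the monodromy filtration of $N_0$ centered at $j$.

Let $L$ be the monodromy filtration of $N_0$ on $E_k$, centered at $0$. Put $L_a=L_{\lfloor a\rfloor}$ for real $a$.

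**Definition 3.2.** The *slope* $\sigma=\sigma(N,W)$ is the least number $\sigma\ge1$ such that, relative to some real grading of $W$,
$$N_k\in L_{\sigma k-2}E_k\qquad\text{for all }k\ge1. \tag{3.3}$$

The minimum exists and is rational, since the conditions (3.3) change only at finitely many rational values of $\sigma$.

**Lemma 3.4.** *The relative weight filtration exists if and only if $\sigma=1$.*

*Proof.* A grading transports the direct sum of the shifted monodromy filtrations on $Gr^W$ to a filtration $M$ of $V$. Condition (3.3) with $\sigma=1$ says that $N$ lowers $M$ by two. Conversely, a relative weight filtration is unique, hence real. Since two filtrations can be split simultaneously, it arises from a real grading in this way. ∎

We use the following facts about the pure variations $Gr^W\mathcal V$.

**Theorem 3.5 [S], [CKS].** *The image of $\psi$ in $\check{\mathcal D}$ extends holomorphically to $s=0$, with value $e^{i\epsilon}.F_0$, where:*

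1. *$F_0$ and the monodromy filtrations define $\mathbb R$-split mixed Hodge structures on the $Gr^W_j$, with bigrading $J^{p,q}$.*
2. *The operator $H$ acting by $p+q-j$ on $J^{p,q}\subseteq Gr^W_j$ belongs to a real $sl_2$-triple $(N_0,H,N_0^+)$ of infinitesimal isometries. The operators $N_0$ and $N_0^+$ have types $(-1,-1)$ and $(1,1)$.*
3. *$\epsilon$ is an infinitesimal isometry with $\operatorname{ad}H$-weights at most $-2$.*
4. *$e^{wN_0}.F_0\in\mathcal D$ for $\operatorname{Im}w>0$.*

**Lemma 3.6.** *There is a real grading $Y$ satisfying (3.3) for which $N_k\in\ker(\operatorname{ad}N_0^+)$ for all $k\ge1$.*

*Proof.* This is the normalization used by Deligne [D2] when $\sigma=1$. Start with a grading satisfying (3.3), so that $N$ has weights at most $-2$ for $H+\sigma Y$.

Suppose that $N_j$ is normalized for $j<k$. Write $N_k=c+[N_0,\alpha]$, with $c\in\ker(\operatorname{ad}N_0^+)$ and $\alpha\in E_k$ real of $H$-weights at most $\sigma k$. Changing the grading by $e^{-\alpha}$ has the effect of replacing $N$ by $\operatorname{Ad}(e^\alpha)N$. This fixes $N_j$ for $j<k$ and replaces $N_k$ by $c$. It preserves (3.3), because $\alpha$ has weights at most $0$ for $H+\sigma Y$. ∎

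We fix such a $Y$ and use it to identify $V$ with $Gr^W$. Let $\mathfrak n$ be the part of $\mathfrak u_1$ with first $J$-index negative. Then $\mathfrak u_1=\mathfrak n\oplus F_0^0\mathfrak u_1$ is a sum of two $Y$-graded subalgebras. By induction on the weight, $f\mapsto e^f.F_0$ is an isomorphism of varieties $\mathfrak n\cong U_1.F_0$. Therefore, near $s=0$,
$$\psi(s)=\gamma(s)e^{f(s)}.F_0. \tag{3.7}$$
Here $\gamma(s)\in G_{\mathbb C}$ commutes with $Y$ and is holomorphic at $0$, with $\gamma(0)=e^{i\epsilon}$. The function $f=\sum_{k\ge1}f_k$ takes values in $\mathfrak n$ and is holomorphic for $s\ne0$. The variation is regular if and only if $f$ is holomorphic at $0$.

## §4. Criteria for Admissibility

All estimates below are for $y\to\infty$ or $R\to\infty$, uniformly in $x$. The letter $C$ denotes a constant which may change from line to line. Put $\Omega_R=[0,1]\times[1,R]$ and
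$$A(R)=\int_{\Omega_R}\sum_{k\ge0}y^{-k}\|\theta_k\|^2\,dx\,dy,\qquad B(R)=\int_{\Omega_R}\|\theta_1\|^2\,dx\,dy.$$

**Theorem 4.1.** *Let $\mathcal V\to\Delta^*$ be a variation of graded-polarized real mixed Hodge structure with unipotent monodromy, of slope $\sigma$.*

(I) *If $\mathcal V$ is regular, then $\|\theta_k\|=O(y^{\sigma k/2-1})$ and $\|\delta_k\|=O(y^{\sigma k/2})$ for all $k$. If moreover $\sigma=1$, then $\|\theta_1\|=O(y^{-1})$.*

(II) *If $\mathcal V$ is regular and $\sigma>1$, there is a $k\ge1$ such that $\sigma k$ is an integer and*
$$\|\theta_k\|\sim c\,y^{\sigma k/2-1},\qquad c>0.$$
*If this $k$ is at least $2$, then also $\|\delta_k\|\sim c'y^{\sigma k/2}$ with $c'>0$.*

(III) *If $\mathcal V$ is not regular, there is a $k\ge1$ such that*
$$\int_{\Omega_R}\|\theta_k\|^2dx\,dy\ge R^{-C}e^{4\pi R}.$$
*If this $k$ is at least $2$, then also $\sup_{\Omega_R}\|\delta_k\|\ge R^{-C}e^{2\pi R}$.*

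Parts (I) and (II) are proved in §7, and part (III) in §8. We first draw the consequences.

**Theorem 4.2.** *For $\mathcal V$ as above, the following are equivalent:*

- (a) *$\mathcal V$ is admissible;*
- (b) *$\sum_ky^{-k}\|\theta_k\|^2=O(y^{-2})$;*
- (c) *$A(R)$ is bounded;*
- (c′) *$A(R)=o(\log R)$;*
- (d) *$B(R)$ is bounded, and $\|\delta_k\|=O(y^{k/2})$ for all $k\ge2$;*
- (d′) *$B(R)=o(R)$, and $\|\delta_k\|=o(y^{(k+1)/2})$ for all $k\ge2$.*

*Proof.* By Lemma (3.4) and part (I), condition (a) implies (b) and (d). Clearly (b) implies (c), (c) implies (c′), and (d) implies (d′).

If (a) fails, we are in case (II) or (III). In case (II), $\sigma k\ge k+1$, so $y^{-k}\|\theta_k\|^2$ is bounded below by a positive multiple of $1/y$. This contradicts (c′). If $k=1$ then $B(R)$ grows at least linearly, and if $k\ge2$ then $\|\delta_k\|$ grows at least like $y^{(k+1)/2}$. Either contradicts (d′). In case (III), the exponential lower bounds contradict both conditions. ∎

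*Remark.* The thresholds in (c′) and (d′) are sharp for every $k$. Let $T$ be the weight $-1$ variation of the curves $\mathbb C/(\mathbb Z+\mathbb Zz)$, and let $T_0$ be that of a constant elliptic curve. Put $K=T_0\otimes\operatorname{Sym}^{k-1}T$. On $\mathbb R(0)\oplus K$ take the direct sum of the limiting Hodge filtrations, and let $N$ send $1$ to a non-zero real highest weight vector of $K$. This vector lies in $F^{-1}$, so we obtain a horizontal orbit. Its slope is $(k+1)/k$.

All the conditions of Theorem (4.2) are unchanged by the substitution $s\mapsto s^m$. The theorem therefore applies to quasi-unipotent monodromy, and in particular to every integral variation.

Over a base of higher dimension, admissibility is defined by restriction to curves. We use Kashiwara's theorem [Kas, §4.5]: a graded-polarizable variation on a Zariski open subset of a complex manifold is admissible if it is admissible away from a closed analytic subset of codimension at least two.

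**Corollary 4.3.** *Let $D$ be a divisor in a complex manifold $\bar S$, and let $\mathcal V$ be a graded-polarized variation on $\bar S-D$ with quasi-unipotent local monodromy. Suppose that each irreducible component of $D$ contains a smooth point of $D$ with a chart $(s,t)$, $D=\{s=0\}$, in which one of the conditions of Theorem (4.2) holds on the disks $t=\mathrm{const}$ for a set of $t$ of positive measure. Then $\mathcal V$ is admissible.*

*Proof.* Work near a smooth point of $D$, and make the monodromy unipotent by extracting a root of $s$. By Schmid's nilpotent orbit theorem, (3.7) holds locally with holomorphic dependence on $t$. The negative Laurent coefficients of $f(s,t)$ in $s$ are holomorphic functions of $t$.

Near a density point of the given set, these coefficients vanish on a set of positive measure, hence identically. The identity theorem propagates their vanishing along the part of the component which lies in the smooth locus of $D$; this part is connected. The pair $(N,W)$ is constant up to conjugacy along it, and has a relative weight filtration by Theorem (4.2).

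The pullback to any disk meeting $D$ only at a smooth point is therefore regular, with monodromy logarithm a positive multiple of $N$. Hence $\mathcal V$ is admissible away from the singular locus of $D$, and Kashiwara's theorem applies. ∎

**Corollary 4.4.** *Let $\bar S$ be a projective manifold of dimension $n$ with Kähler form $\omega$. Let $\nu$ be a holomorphic horizontal normal function on $\bar S-D$, for a polarized integral variation of weight $-1$. If its Betti form $\beta$ satisfies $\int\beta\wedge\omega^{n-1}<\infty$, then $\nu$ is admissible and its zero locus is algebraic.*

*Proof.* Here $\delta=0$. By Fubini's theorem, condition (d) holds on almost every transverse disk, so $\nu$ is admissible. The zero locus of an admissible normal function is algebraic by [BP]. ∎

## §5. Heights of Biextensions

Let $\mathcal V\to\Delta^*$ be an integral variation with unipotent monodromy and graded pieces $\mathbb Z(0)$, $\mathcal H$, $\mathbb Z(1)$, where $\mathcal H$ is polarized of weight $-1$. Its archimedean height $h(s)$ is, up to a fixed factor, the real number $\delta_2$ [H1].

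Call $\mathcal V$ *symmetric* if the polarization identifies the extension $W_{-1}\mathcal V$ with the twisted dual of $\mathcal V/W_{-2}$. This is the case of a normal function paired with itself. Hain's curvature formula [H2, §13], which is local on the base, then reads
$$(\partial_x^2+\partial_y^2)h=\kappa\|\theta_1\|^2 \tag{5.1}$$
for a constant $\kappa\ne0$. The next result is a converse to [P, Theorem (5.19)].

**Theorem 5.2.** *A symmetric biextension variation is admissible if and only if $h(s)=o(\log^2|s|)$. In that case $h(s)=O(-\log|s|)$.*

*Proof.* Admissibility gives $h=O(y)$ by Theorem (4.2).

Conversely, suppose $h=o(y^2)$, and put $m(y)=\kappa^{-1}\int_0^1h\,dx$. By (5.1), $m$ is convex and $B(R)=m'(R)-m'(1)$. Since $m'(R)\le(m(2R)-m(R))/R$, we get $B(R)=o(R)$. This excludes $k=1$ in cases (II) and (III) of Theorem (4.1).

The bound on $h$ excludes $k=2$ in case (III). In case (II), the proof in §7 shows that $\sigma k-2$ is a weight of $H$ on $E_k$. Since $E_2$ has rank one, $k=2$ would force $\sigma=1$. Thus $\mathcal V$ is regular of slope $1$. ∎

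## §6. Comparison of Period Maps

In this section we compare two period maps which agree modulo $U_k$. To leading order, their difference is a section of the pure variation $E_k$ which satisfies linear equations. We write $\partial=\partial/\partial z$ and $\bar\partial=\partial/\partial\bar z$ for flat derivatives.

**Lemma 6.1.** *Let $F(z)$ and $F'(z)$ be holomorphic maps into $\mathcal M$ with $F(z)=u(z).F'(z)$, where $u(z)\in U_k$. Let $g(z)\in U_1$ be the element carrying $Y_{F'(z)}$ to $Y_{F(z)}$. Then $g(z)\in U_k$, and its class $v(z)\in E_k$ satisfies:*

1. *$v$ is congruent to the class of $u$ modulo $F^0E_k$;*
2. *$\eta:=\operatorname{Im}v$ lies in $\Lambda E_k$ and equals $\delta_k(F)-\delta_k(F')$;*
3. *$\bar\partial v\in F^0E_k$, and $\partial v\equiv\theta_k(F)-\theta_k(F')$ modulo $F^0E_k$.*

*Moreover, $\theta_j(F)=\theta_j(F')$ for $j<k$.*

*Proof.* Both bigradings lift the same Hodge decomposition of $Gr^W$. Hence $g$ carries the bigrading of $F'$ to that of $F$, and in particular $F=g.F'$. By (2.2),
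$$e^{-2i\delta(F)}=\bar g\,e^{-2i\delta(F')}g^{-1}.$$

Suppose that $g\in U_j$ has class $v$. Since $U_j/U_{j+1}$ is central in $U_1/U_{j+1}$, the element $\operatorname{Ad}(g^{-1})\delta(F)-\delta(F')$ lies in $\mathfrak u_j$ and has class $\operatorname{Im}v$. It also lies in $\Lambda_{F'}$. Thus $\operatorname{Im}v\in\Lambda E_j$, and it equals $\delta_j(F)-\delta_j(F')$.

Now $u^{-1}g$ fixes $F'$. If $j<k$, this gives $v\in F^0E_j$, and then $v=0$ by (2.3). Hence $g\in U_k$. Taking $j=k$ gives (1) and (2).

Finally, differentiate $F=g.F'$. Modulo $F'^0\mathfrak g_{\mathbb C}$ we obtain
$$\operatorname{Ad}(g^{-1})\theta(F)\equiv\theta(F')+g^{-1}\partial g,\qquad g^{-1}\bar\partial g\equiv0.$$
The remaining assertions are the components of these equations relative to $Y_{F'}$. ∎

Assume now that the common image of $F$ and $F'$ in $\mathcal D$ is horizontal, so that $E_k$ is a variation of Hodge structure. Let $\pi$ and $P$ be the Hodge projections onto $\overline{F^0E_k}$ and $E_k^{-1,1-k}$.

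**Lemma 6.2.** *Under this assumption,*
$$\partial v=\theta_k(F)-\theta_k(F'), \tag{6.3}$$
$$\|\bar\partial v\|\le\|\pi\partial v\|+C\|\theta_0\|\,\|\eta\|, \tag{6.4}$$
$$P\partial v=2iP\partial\eta\qquad\text{if }k\ge2. \tag{6.5}$$

*Proof.* We have
$$\partial v=\partial\bar v+2i\,\partial\eta,\qquad \partial\bar v=\overline{\bar\partial v}\in\overline{F^0E_k}.$$
The operator $\partial$ maps sections of $E_k^{p,q}$ into $E_k^{p,q}\oplus E_k^{p-1,q+1}$, and its second component is $\operatorname{ad}\theta_0$. Thus $\partial\eta$ has types $p<0$, $q\le0$, and $\|\pi\partial\eta\|\le C\|\theta_0\|\|\eta\|$.

It follows that $\partial v$ has no component in $F^0E_k$, so the congruence in Lemma (6.1) is the equality (6.3). Applying $\pi$ to the displayed identity gives (6.4). For $k\ge2$ the projection $P$ annihilates $\overline{F^0E_k}$, which gives (6.5). ∎

## §7. Regular Singularities

Let $F(z)=e^{zN}\gamma(s)e^{f(s)}.F_0$ with $f$ holomorphic at $0$. For the moment we do not assume that $F$ is horizontal. Let $N_{k,n}$ and $f_{k,n}$ be the components of $N_k$ and $f_k(0)$ of $H$-weight $n$. Let $\rho$ be the least number with $\rho\ge\sigma$ and $n\le\rho k$ whenever $f_{k,n}\ne0$. Put
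$$t(y)=y^{(H+\rho Y)/2},\qquad \hat N=N_0+\sum_{n+2=\rho k}N_{k,n},\qquad \hat f=\sum_{n=\rho k}f_{k,n},$$
$$\hat F(w)=e^{w\hat N}e^{\hat f}.F_0.$$

The image of $\hat F(w)$ in $\check{\mathcal D}$ is $e^{wN_0}.F_0$, so $\hat F(w)\in\mathcal M$ for $\operatorname{Im}w>0$. This orbit is homogeneous:
$$\hat F(x+yw)=e^{x\hat N}t(y)^{-1}.\hat F(w). \tag{7.1}$$

**Theorem 7.2.** *As $y\to\infty$, the maps $w\mapsto t(y)e^{-xN}.F(x+yw)$ converge to $\hat F(w)$, locally uniformly in $w$ and uniformly in $x$. Consequently,*
$$\|\theta_k(F)(z)\|=y^{\rho k/2-1}\big(\|\theta_k(\hat F)(i)\|+o(1)\big),$$
$$\|\delta_k(F(z))\|=y^{\rho k/2}\big(\|\delta_k(\hat F(i))\|+o(1)\big).$$
*If $\rho=1$, the terms $o(1)$ are $O(y^{-1/2})$.*

*Proof.* The map in question is $t(y)e^{ywN}\gamma(s)e^{f(s)}.F_0$, with $|s|=e^{-2\pi y\operatorname{Im}w}$. The element $t(y)$ fixes $F_0$. Conjugation by $t(y)$ sends
$$yN_0\mapsto N_0,\qquad yN_{k,n}\mapsto y^{(n+2-\rho k)/2}N_{k,n},\qquad f_{k,n}\mapsto y^{(n-\rho k)/2}f_{k,n},$$
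and sends $\gamma(0)$ to $1+O(y^{-1})$. The differences $\gamma(s)-\gamma(0)$ and $f(s)-f(0)$ remain exponentially small after conjugation.

This proves convergence, with the stated rate when $\rho=1$. Derivatives converge by Cauchy's estimates. The two formulas follow from Lemma (2.4) with $\tau=y^\rho$. ∎

From now on in this section, let $F$ be horizontal. Then its limit $\hat F$ is horizontal too.

**Lemma 7.3.** *If $\hat N_j=0$ for $1\le j\le m$, then $\hat f_j=0$ for $1\le j\le m$. In particular, $\rho=\sigma$.*

*Proof.* Horizontality means that $\operatorname{Ad}(e^{-\hat f})\hat N$ lies in $F_0^{-1}\mathfrak g_{\mathbb C}$. Suppose that $j\le m$ is minimal with $\hat f_j\ne0$. The component of this element in $E_j$ is $[N_0,\hat f_j]$. Its first $J$-indices are at most $-2$, so it vanishes. This is impossible, because $\hat f_j$ has positive $H$-weight and $N_0$ is injective on positive weights.

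If $\rho>\sigma$, then $\hat N=N_0$ and $\hat f\ne0$, contrary to what we have just shown. ∎

**Theorem 7.4.** *Suppose that $\hat N\ne N_0$, and let $k\ge1$ be minimal with $\hat N_k\ne0$. Then $\theta_k(\hat F)(i)\ne0$. If $k\ge2$, then also $\delta_k(\hat F(i))\ne0$.*

*Proof.* Put $c=\hat N_k$. By Lemma (3.6), $c$ is a real highest weight vector in $E_k$, of weight $n=\sigma k-2\ge0$.

Let $F'(w)=e^{wN_0}.F_0$. This orbit is split by the real grading $Y$, so $\delta(F')=0$ and $\theta_j(F')=0$ for $j\ge1$. By Lemma (7.3), $\hat F(w)\in U_k.F'(w)$. Let $g$ and $v$ be given by Lemma (6.1). Then
$$\partial v=\theta_k(\hat F),\qquad \eta=\delta_k(\hat F).$$
By functoriality, $g(w+x)=e^{x\hat N}g(w)e^{-xN_0}$ for real $x$. Taking classes and differentiating gives
$$\partial_xv=c+N_0v. \tag{7.5}$$

Suppose that $\theta_k(\hat F)(i)=0$. By (7.1) and Lemma (2.4), $\theta_k(\hat F)$ vanishes identically. Thus $\partial v=0$, and $\bar v$ is holomorphic. By (7.5), its derivative is $b=c+N_0\bar v$. Hence $\partial b=N_0b$, and
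$$b(w)=e^{wN_0}b_0,\qquad b_0\equiv c\mod N_0E_k.$$

On the other hand, Lemma (6.1) gives
$$b(w)=\overline{\bar\partial v}\in e^{\bar wN_0}\,\overline{F_0^0E_k}.$$
Therefore $e^{2iyN_0}b_0\in\overline{F_0^0E_k}$ for all $y>0$. It follows that $b_0$ belongs to
$$\mathcal S=\Big\{a\in E_k\ \Big|\ N_0^ja\in\bigoplus_{q\ge0}J^{p,q}\text{ for all }j\ge0\Big\}.$$

The space $\mathcal S$ is stable under $H$. It is also stable under the projections onto the $sl_2$-isotypical components, because these commute with $N_0$ and preserve the bigrading. Projecting $b_0$ onto the highest weight vectors of weight $n$ shows that $c\in\mathcal S$.

Now $N_0^n$ has type $(-n,-n)$ and is injective in weight $n$. Hence every component $c^{p,q}\ne0$ has $q\ge n$. Since $c$ is real, every such component also has $p\ge n$. But $p+q=n-k<2n$. Thus $c=0$, a contradiction.

Finally, let $k\ge2$. If $\delta_k(\hat F(i))=0$, then $\eta$ vanishes identically by (7.1). Horizontality and (6.5) then give $\theta_k(\hat F)=P\partial v=0$, which we have excluded. ∎

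*Proof of Theorem (4.1), parts (I) and (II).* The first bounds in (I) follow from Theorem (7.2), since $\rho=\sigma$.

Suppose that $\sigma=1$. Then $\hat N_1=0$, because there is no highest weight vector of weight $-1$. Hence $\hat f_1=0$ by Lemma (7.3), and $\hat F(w)\in U_2.(e^{wN_0}.F_0)$. Lemma (6.1) gives $\theta_1(\hat F)=0$. The error estimate in Theorem (7.2) then yields $\|\theta_1\|=O(y^{-1})$.

Suppose that $\sigma>1$. The minimality of $\sigma$ implies $\hat N\ne N_0$. For the index $k$ of Theorem (7.4), the number $\sigma k-2$ is a weight of $H$ on $E_k$, hence an integer. Part (II) follows from Theorems (7.2) and (7.4). ∎

## §8. Irregular Singularities

Suppose now that $\mathcal V$ is not regular. Let $k$ be minimal such that the function $f_k$ in (3.7) is singular at $0$. Define
$$F'(z)=e^{zN}\gamma(s)\exp\big(f_1(s)+\dots+f_{k-1}(s)\big).F_0$$
for $y\ge a$, where $a\ge2$ is large.

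This map need not be horizontal, but Theorem (7.2) applies to it. Hence $\theta_k(F')$ and $\delta_k(F')$ are $O(y^C)$, and $\|\theta_0\|=O(1/y)$. The same theorem shows that, for $0\le x\le1$, the Hodge norm on $E_k$ is comparable to a fixed norm up to factors $y^{\pm C}$.

We have $F(z)=u(z).F'(z)$, where $u(z)\in U_k$ has class $e^{zN_0}\gamma(s)f_k(s)$. Let $v$ and $\eta$ be as in Lemma (6.1). Since $F$ and $F'$ have the same monodromy, $v(z+1)=e^{N_0}v(z)$.

Choose a linear form $\ell$ on $E_k$, vanishing on $F_0^0E_k$, such that $\ell(f_k(s))$ has a non-zero Laurent coefficient $b$ at some power $s^{-m}$ with $m\ge1$. For $R\ge a$ put
$$\varphi(x)=e^{2\pi imx}\,\ell\circ\gamma\big(e^{2\pi i(x+iR)}\big)^{-1}\circ e^{-(x+iR)N_0},\qquad I(y)=\int_0^1\varphi(x)\,v(x+iy)\,dx.$$
The integrand is periodic in $x$, and $\varphi$ and $d\varphi/dx$ are $O(R^C)$ on $[0,1]$. By Lemma (6.1)(1), the integrand at $y=R$ equals $e^{2\pi imx}\ell(f_k(s))$. Therefore
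$$I(R)=b\,e^{2\pi mR}. \tag{8.1}$$
We bound $I(R)$ in two ways.

**Lemma 8.2.** $\ |I(R)|\le R^C\Big(1+\int_{\Omega_R}\|\theta_k(F)\|^2dx\,dy\Big)^{1/2}$.

*Proof.* We have $\partial_yv=i(\partial v-\bar\partial v)$ and $\|\eta\|\le\|v\|$. The flat and metric connections on $E_k$ differ by $O(1/y)$. Hence (6.3) and (6.4) give
$$\partial_y\|v\|\le\frac Cy\|v\|+2\|\theta_k(F)\|+y^C.$$
By Gronwall's inequality,
$$\|v(x+iR)\|\le R^C\Big(1+\int_a^R\|\theta_k(F)(x+iy)\|\,dy\Big).$$
Integrate over $x$ and apply the Cauchy–Schwarz inequality. ∎

**Lemma 8.3.** *If $k\ge2$, then $|I(R)|\le R^C\big(1+\sup_{\Omega_R}\|\delta_k(F)\|\big)$.*

*Proof.* Since $F$ is horizontal, $\theta_k(F)=P\theta_k(F)$. Since $k\ge2$, also $\pi\theta_k(F)=0$. By (6.3), both $(1-P)\partial v$ and $\pi\partial v$ are therefore $O(y^C)$. Equations (6.4) and (6.5) now give
$$\partial_yv=-2P\partial\eta+O(\|\eta\|+y^C).$$

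Insert this into $I(R)-I(a)=\iint\varphi\,\partial_yv\,dx\,dy$, and write
$$\varphi P\partial\eta=\partial(\varphi P\eta)-\partial(\varphi P)\,\eta.$$
The function $\varphi P\eta$ is periodic in $x$, so the first term contributes only boundary integrals at $y=a$ and $y=R$. The derivative of the Hodge projection $P$ is $O(\|\theta_0\|)$. Consequently
$$|I(R)|\le R^C\Big(1+\sup_{a\le y\le R}\|\eta\|\Big).$$
The lemma follows, since $\eta=\delta_k(F)-\delta_k(F')$ and $\delta_k(F')=O(y^C)$. ∎

Comparing these two lemmas with (8.1) proves part (III), and completes the proof of Theorem (4.1).

## References

[BP] P. Brosnan and G. Pearlstein, *On the algebraicity of the zero locus of an admissible normal function*, Compositio Math. **149** (2013).

[CKS] E. Cattani, A. Kaplan and W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. **123** (1986).

[D1] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS **52** (1980).

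[D2] P. Deligne, letter to E. Cattani and A. Kaplan (1993); see [P, Theorem (3.16)].

[H1] R. Hain, *Biextensions and heights associated to curves of odd genus*, Duke Math. J. **61** (1990).

[H2] R. Hain, *Normal functions and the geometry of moduli spaces of curves*, Handbook of Moduli, vol. I (2013).

[HP] T. Hayama and G. Pearlstein, *Asymptotics of degenerations of mixed Hodge structures*, arXiv:1403.1971.

[Kas] M. Kashiwara, *A study of variation of mixed Hodge structure*, Publ. RIMS **22** (1986).

[Kat] K. Kato, *Height functions for motives*, Selecta Math. **24** (2018).

[KNU] K. Kato, C. Nakayama and S. Usui, *SL(2)-orbit theorem for degeneration of mixed Hodge structure*, J. Algebraic Geom. **17** (2008).

[P] G. Pearlstein, *$\mathrm{SL}_2$-orbits and degenerations of mixed Hodge structure*, arXiv:math/0309439.

[S] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. **22** (1973).

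[SZ] J. Steenbrink and S. Zucker, *Variation of mixed Hodge structure I*, Invent. Math. **80** (1985).

[Z] S. Zucker, *Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric*, Ann. of Math. **109** (1979).
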